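\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\g}{\mathfrak g}\newcommand{\m}{\mathfrak m}\newcommand{\n}{\mathfrak n}
\newcommand{\dd}{\mathfrak d}\newcommand{\q}{\mathfrak q}\newcommand{\p}{\mathfrak p}
\newcommand{\cA}{\mathcal A}\newcommand{\cG}{\mathcal G}\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}\newcommand{\cO}{\mathcal O}\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}\newcommand{\cH}{\mathcal H}\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Ad}{Ad}
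\newcommand{\der}{\mathrm{der}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}\ }

\title[Independence of $\ell$ for monodromy groups]{Independence of $\ell$ for the monodromy groups of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety over a number field. We prove that the Zariski closure of the image of its $\ell$-adic Galois representation, with all its connected components, is independent of $\ell$ up to conjugacy over $\C$. Hence the Sato--Tate group of $A$ is well defined, and the Galois modules of Tate classes on the powers of $A$ are independent of $\ell$. The Mumford--Tate conjecture is neither assumed nor proved. The main tool is an auxiliary polynomial on congruence covers of a Shimura variety. It shows that the monodromy group has simple image in each simple factor of the Mumford--Tate group.
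\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\hd{1.1. The problem.}
Let $K\subset\Qb\subset\C$ be a number field, with absolute Galois group $\Gal(K)$. Let $A$ be a polarized abelian variety over $K$. Put $L=H_1(A(\C),\Z)$ and $V=V_A=L\otimes\Q$, and let $\psi$ be the polarization form. Let $\mu$ be the Hodge cocharacter, whose weights on $V_\C$ are $0$ and $1$. Let $M=M_A$ be the Mumford--Tate group.

For a prime $\ell$, let $\rho_\ell:\Gal(K)\to\GL(V\otimes\Q_\ell)$ be the action on the Tate module. Its \emph{monodromy group} $\cG_\ell$ is the Zariski closure of the image, and $G_\ell$ denotes the identity component. By a \emph{realization} we mean a field embedding $\iota:\Q_\ell\to\C$ for some $\ell$. It gives a complex representation $\rho_\iota$ and groups $G_\iota\subset\cG_\iota\subset\GL(V_\C)$.

\hd{1.1.1. Conjecture (Mumford--Tate).} {\it We have $G_\ell=M_{\Q_\ell}$.}

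\medskip
The conjecture describes the Galois image in terms that do not involve $\ell$. It implies that the whole group $\cG_\iota$ is independent of $\iota$ [CC], as Serre's general conjectures predict [Se2]. This is needed even to speak of \emph{the} Sato--Tate group of $A$. Our goal is to prove this consequence, up to conjugacy, for every abelian variety. We use the following known results.

\hd{1.1.2. Theorem (Deligne [De2]; Sen [Sen], Blasius [Bl]).} {\it The group $\Gal(K)$ acts through a finite quotient on the rational Hodge classes in $\End(V^{\otimes a})$, and for each $\ell$ this action is conjugation by $\rho_\ell$. Hence $G_\iota\subset M_\C$, each $\rho_\iota(\sigma)$ normalizes $M_\C$, and the coset $\rho_\iota(\sigma)M_\C$ is independent of $\iota$. Moreover, $\mu$ is $M(\C)$-conjugate to a cocharacter of $G_\iota$.}

\hd{1.1.3. Theorem (Faltings [Fa]).} {\it The group $G_\iota$ is reductive. Both $G_\iota$ and $M_\C$ have commutant $\End(A_{\Qb})\otimes\C$ in $\End(V_\C)$.}

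\medskip
Let $v$ be a place of good reduction and $\pi_v$ the Frobenius endomorphism of the reduction $A_v$. The \emph{Frobenius torus} $T_v$ is the identity component of the $\Q$-group generated by $\pi_v$ in the units of $\Q[\pi_v]$.

\hd{1.1.4. Theorem (Serre [Se3]; see also [Ch]).} {\it The kernel of $\Gal(K)\to\cG_\ell/G_\ell$ is independent of $\ell$. If it is all of $\Gal(K)$, then for $v$ in a set of density one, $T_{v,\Q_\ell}$ is a maximal torus of $G_\ell$ for every $\ell$ prime to $v$.}

\hd{1.1.5. Theorem ([Va, Thm.~1.3.1]).} {\it The groups $G_\iota$ and $M_\C$ have the same connected center.}

\hd{1.1.6. Theorem (Pink [Pi, Thms.~3.18, 5.10, Cor.~5.11]).} {\it The group $G_\iota$ is generated by cocharacters with weights $0$ and $1$ on $V_\C$. Each simple ideal of $\Lie G_\iota$ is classical, and its non-trivial simple submodules in $V_\C$ are minuscule.}

\hd{1.1.7. Lemma (Zarhin [Za]).} {\it Two nested connected reductive subgroups of $\GL_n(\C)$ with the same rank and the same commutant are equal.}

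\hd{1.1.8. Theorem (Milne's rationality conjecture, proved in [OA]).} {\it Let $B$ be an abelian variety over $\Qb$ with good reduction at a place above $p$. Pair the specialization of a rational Hodge class on $B$ with a product of divisor classes of complementary degree on the reduction. The result is a rational number, and it is the same in $\ell$-adic cohomology for all $\ell\ne p$.}

\hd{1.2. Conventions.}
Reductive groups are connected. Superscripts $\der$ and $\ad$ denote derived and adjoint groups. We identify a complex algebraic group with its group of points. The \emph{degree} of a locally closed subset of a projective space is the sum of the degrees of the closures of its irreducible components. In Sections 3 to 5, the letters $c$ and $C$ denote positive constants that depend only on the data fixed in Section 3. They may change from line to line.

\hd{1.3. Our results.}

\hd{1.3.1. Main Theorem.} {\it Let $\iota_1$ and $\iota_2$ be two realizations, attached to any two primes. There is an element $f\in\Sp(V_\C,\psi)$, commuting with $\End(A_{\Qb})$, such that
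$$f\,\rho_{\iota_1}(\sigma)\,G_{\iota_1}\,f^{-1}=\rho_{\iota_2}(\sigma)\,G_{\iota_2}\qquad\text{for all }\sigma\in\Gal(K).$$
In particular $f\cG_{\iota_1}f^{-1}=\cG_{\iota_2}$.}

\medskip
There is no condition on $A$ or on the primes, and $K$ is not enlarged. The Sato--Tate group attached to $\iota$ is a maximal compact subgroup of $\cG_\iota\cap\Sp(V_\C,\psi)$; see [FKRS].

\hd{1.3.2. Corollary.} {\it Up to conjugacy in $\Sp(V_\C,\psi)$, the Sato--Tate group of $A$ over $K$ depends neither on $\ell$ nor on $\iota$.}

\hd{1.3.3. Corollary.} {\it Let $B$ be a power of $A$.

{\rm(a)} The dimensions and multiplicities of the irreducible $\Gal(K)$-constituents of $H^i(B_{\Qb},\Qb_\ell)$ are independent of $\ell$.

{\rm(b)} Consider the Tate classes in $H^{2j}(B_{\Qb},\Q_\ell(j))$, that is, the classes fixed by an open subgroup. The representation of $\Gal(K)$ on them has an integer-valued character that is independent of $\ell$.}

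\medskip
The arithmetic heart of the proof is the next theorem. It does not use Theorem 1.1.8.

\hd{1.3.4. Theorem.} {\it Let $\m$ be a simple ideal of $\Lie M_\C$. For every realization $\iota$, the projection of $\Lie G_\iota$ to $\m$ is a simple Lie algebra.}

\medskip
We do not prove Conjecture 1.1.1. Subsection 6.6 says where the method stops.

\hd{1.4. Earlier results.}
Serre proved that the rank, the formal character and the component group of $\cG_\ell$ are independent of $\ell$. Larsen and Pink [LP] compared the groups of an abstract compatible system for $\ell$ in a set of density one. Their examples show the limits of what characteristic polynomials can give. Further invariants were compared by Hui [Hu] and, for abelian varieties, by Pink [Pi]. Over function fields of positive characteristic, independence of $\ell$ is due to Chin [Chn] for identity components and to Drinfeld [Dr] for the full semisimple groups. Those proofs rest on the Langlands correspondence.

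Over number fields, the Main Theorem was known when Conjecture 1.1.1 is known; see [BK], [CC]. This includes the cases treated by Vasiu [Va] and, by Commelin [Co], their products. Kisin and Zhou [KZ] compared Frobenius classes in the connected group $M$. We need all components, which is why we quote Theorem 1.1.8.

The recent preprint [Is] takes as hypotheses some general statements of Mumford--Tate type, which it attributes to other manuscripts. We have not seen those manuscripts and do not use them. Conjecture 1.1.1 would imply all the results of Subsection 1.3.

\hd{1.5. On the proofs.}
Suppose that several isomorphic simple factors of $G_\iota$ lay in one simple factor of $M_\C$. The Galois group could permute them without Hodge theory seeing it, and Frobenius elements would reveal only the cycle types of these permutations. Cycle types do not determine a permutation action. Theorem 1.3.4 removes this obstacle.

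To prove that theorem, assume that two simple factors of $G_\iota$ map non-trivially to $\m$. The first produces a Galois-stable Hecke orbit with exponentially many points of height at most $n$. The second produces an endomorphism modulo $v$ that persists along the whole orbit. On a congruence cover, this endomorphism confines the reductions of the orbit to a tiny fraction of the sheets. The box principle then gives a polynomial that is $v$-adically so small on the orbit that it vanishes at all its points of height at most $n$. By induction on the dimension, there are only polynomially many such points. This is a contradiction.

The use of large covers in the determinant method of [BP] is due to Ellenberg, Lawrence and Venkatesh [ELV]. The descent through subvarieties of controlled degree follows the pattern of [EY]. Section 2 uses the shifting process of [Va, Sect.~5], based on [De1] (see also [No]), and a twisting argument of the kind used in [Co].

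Section 6 deduces the Main Theorem. We match in turn the identity components, the outer actions of the Galois group, and a central cocycle.

\section{Complements on Mumford--Tate groups}

In this section we enlarge $A$ so that its Mumford--Tate group has convenient representations, and we compare Frobenius elements.

Put $\dd=\Lie M^\der_\C$. Let $\cW=\cW_A$ be the set of isomorphism classes of the following $\dd$-modules: take a simple ideal of $\dd$ and a non-trivial simple submodule of $V_\C$ for that ideal, and let the other ideals act by zero. The set $\cW$ is finite. It is stable under duality and under $\mathrm{Aut}(\C)$. By Theorem 1.1.3, each $W\in\cW$ is simple under $\Lie G_\iota^\der$.

\hd{2.1. Fact.} {\it Let $B$ be a complex abelian variety such that $M_{A\times B}\to M_A$ induces an isomorphism of adjoint groups. Then $B$ is defined over $\Qb$.}

\medskip
Indeed, the Shimura varieties of $M_A$ and $M_{A\times B}$ map to that of $M_A^\ad$, and to Siegel varieties, by quasi-finite morphisms defined over $\Qb$. Compare [Va, 5.4.2].

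\hd{2.2. Lemma.} {\it Let $W\in\cW$. There is an abelian variety $B$ as in Fact 2.1 such that the $\dd$-module $V_{B,\C}$ is a non-zero sum of $\mathrm{Aut}(\C)$-conjugates of $W$.}

\begin{proof}
This is the construction of [De1, 2.3.10]. Let $\widetilde M$ be the simply connected cover of $M^\der$. Let $U$ be an irreducible $\Q$-representation of $\widetilde M$ with $W\subset U_\C$. The group $\widetilde M_{\mathbb R}$ is an inner form of a compact group, so complex conjugation takes each constituent of $U_\C$ to its dual. Hence the center $\mathcal K$ of $\End_{\widetilde M}(U)$ is totally real or CM. Choose a CM field $\mathcal K'\supset\mathcal K$ and put $U'=U\otimes_{\mathcal K}\mathcal K'$. Write $U'_\C=\bigoplus U_\tau$, where $\tau$ runs over the embeddings of $\mathcal K'$.

Let $\mu'\in\dd$ be the component of $d\mu$ in $\dd$. On each $U_\tau$ it is either zero or has two eigenvalues that differ by $1$. So we can choose rational numbers $a_\tau$, with $a_\tau+a_{\bar\tau}=1$, such that $\mu'+a_\tau$ has eigenvalues in $\{0,1\}$ on $U_\tau$. The two eigenspaces define a Hodge structure of type $\{(-1,0),(0,-1)\}$ on $U'$. It factors through the group generated by $\widetilde M$ and the torus $\{z\in\mathcal K'^\times: z\bar z\in\Q^\times\}$, and it induces a Cartan involution on this group modulo scalars. It is therefore polarizable, and it defines $B$.
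\end{proof}

\hd{2.3. Definition.} Let $V^0\subset V_\C$ be the subspace killed by $\dd$. We call $A$ \emph{saturated} for $\iota$ if:

(a) every $W\in\cW_A$ occurs in $V_\C$ as a $\dd$-module;

(b) the torus $G_\iota/G_\iota^\der$ acts faithfully on $V^0$.

\hd{2.4. Lemma.} {\it Given finitely many realizations, there is an abelian variety $A'$ over $K$ such that $A\times A'$ is saturated for all of them.}

\begin{proof}
For each $W\in\cW_A$, take $B$ from Lemma 2.2 over a finite extension of $K$, and multiply $A$ by its Weil restriction to $K$. Each simple constituent of $V_{B,\C}$ is acted on by just one simple ideal. By Theorem 1.1.2, applied to the whole product, the same holds for the Galois conjugates of $B$. So the product satisfies (a).

A character of $G_\iota$ gives an $\ell$-adic character of an open subgroup of $\Gal(K)$. It is Hodge--Tate, hence locally algebraic [Se1]. On a smaller open subgroup it therefore occurs in a tensor construction on the Tate module of a CM abelian variety. Multiply by the Weil restrictions of such CM varieties, for a set of generators of the character group and for each given $\iota$. This preserves (a) and the derived groups. An element of the new group $G_\iota$ that acts trivially on the CM factors is killed by all characters of the old one. So it lies in $G_\iota^\der$, and (b) holds.
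\end{proof}

\hd{2.5. Lemma.} {\it Let $A$ be saturated for $\iota$. If $W,W'\in\cW$ are isomorphic as $\Lie G_\iota^\der$-modules, then $W=W'$.}

\begin{proof}
Choose simple $M_\C$-submodules $U,U'$ of $V_\C$ that restrict to $W,W'$. Then $U'\cong U\otimes\chi$ as $G_\iota$-modules, for some character $\chi$. By 2.3 (b), $\chi$ extends to $M_\C$. Let $U''$ be the $M_\C$-module $U\otimes\chi$.

For $\tau\in\mathrm{Aut}(\C)$, the conjugates $\tau U''$ and $\tau U'$ are isomorphic under $G_{\tau\iota}$. This group contains a conjugate of $\mu$, so $\mu$ has weights in $\{0,1\}$ on $\tau U''$. Hence a multiple of the sum of the conjugates of $U''$ is the complexification of a rational representation of $M$ of Hodge type $\{(-1,0),(0,-1)\}$. It equals $V_B$ for an abelian variety $B$ with $M_{A\times B}=M_A$. By Fact 2.1 we may apply Theorem 1.1.3 to $A\times B$. We get $U''\cong U'$ as $M_\C$-modules.
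\end{proof}

\hd{2.6. Proposition.} {\it Let $\iota_1,\iota_2$ be realizations attached to $\ell_1,\ell_2$. Let $\sigma\in\Gal(K)$ be a Frobenius element at a place $v\nmid\ell_1\ell_2$ of good reduction. Then $\rho_{\iota_1}(\sigma)$ and $\rho_{\iota_2}(\sigma)$ are conjugate under $M(\C)$.}

\begin{proof}
Since $M$ is reductive, the $M$-invariant polynomials on $\End(V)$ are spanned by the functions $x\mapsto\mathrm{tr}(u\circ x^{\otimes a})$, where $u\in\End(V^{\otimes a})$ is a Hodge class. The element $\rho_\ell(\sigma)$ is the realization of $\pi_v$, which corresponds through the polarization to a rational divisor class on $A_v^2$. So $\mathrm{tr}(u\circ\rho_\ell(\sigma)^{\otimes a})$ is the pairing of a Hodge class on $A^{2a}$ with a product of $a$ divisor classes on $A_v^{2a}$. By Theorem 1.1.8, our two elements have the same invariants. They are semisimple and normalize $M_\C$, so their $M_\C$-orbits are closed. Hence the orbits coincide.
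\end{proof}

\section{Hecke orbits and Frobenius tori}

In Sections 3 to 5 we assume that Theorem 1.3.4 fails. In this section we construct a Hecke orbit and study its reduction. We allow ourselves finitely many finite extensions of $K$.

\hd{3.1. The setting.}
The projection of $\Lie G_\iota$ to $\m$ is semisimple and non-zero, by Theorems 1.1.3 and 1.1.5. We assume that it is not simple. This projection does not change if we replace $A$ by the variety $B$ of Lemma 2.2, for a module $W$ of $\m$. So we may assume that $M^\ad$ is $\Q$-simple and that each simple $M_\C$-submodule of $V_\C$ is acted on by exactly one simple ideal. We also assume that all endomorphisms of $A$ are defined over $K$ and that the groups $\cG_q$ are connected for all primes $q$.

Extend $\iota$ to $\Qb_\ell$; this embeds $\Qb$ in $\Qb_\ell$. Let $\n\neq\n'$ be simple ideals of $\Lie G_{\ell,\Qb_\ell}$ with non-zero projections to $\m$. Choose $v\nmid\ell$ as in Theorem 1.1.4 and a place $\bar v$ of $\Qb$ above it. Let $k$ be the residue field of $v$, of characteristic $p$. Write $\pi=\pi_v$ and $T=T_v$. We may assume $\pi\in T(\Q)$.

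The roots of $G_\ell$ are characters of $T_{\Qb}$. Let $T_1\subset T_{\Qb}$ be the identity component of the common kernel of the roots of $\n$. It commutes with $\n$ and contains the images of the coroots of $\n'$. The torus $T$ splits over a CM field. Complex conjugation takes each root $\alpha$ to $-\alpha$, because $|\alpha(\pi)|=1$. So $T_1$ is defined over a totally real field. So is $\m$.

Fix a totally real number field $E\subset\Qb$ over which $T_1$ and $\m$ are defined, and whose completion $E_\lambda\subset\Qb_\ell$ splits $G_\ell$. Put
$$V_1=\m\cdot(V\otimes E),\qquad L_1=V_1\cap(L\otimes\cO_E),\qquad m=\dim_EV_1 .$$
The space $V_1$ is cut out by an idempotent of $\End(A)\otimes E$. So $L_1$ is the homology of an abelian subvariety $A_1\subset A\otimes\cO_E$. It has an action of $\cO_E$ and the polarization $\mathrm{Tr}_{E/\Q}\circ\psi$. We introduce three objects.

\begin{itemize}
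\item $H\subset\GL_E(V_1)$ is the absolutely almost simple $E$-group with Lie algebra $\m$. The group $M_E$ acts on $V_1$ through the product of $H$ and a torus that commutes with $H$.
\item $N\subset H(E_\lambda)$ is the image of the $E_\lambda$-points of the split simply connected group with Lie algebra $\n$. It is normalized by $\rho_\ell(\Gal(K))$.
\item $e\in\Lie T_1\subset E[\pi]$ is an element that separates the weights of $T_1$ on $V_1\otimes_E\Qb_\ell$. We scale it so that it is an endomorphism of $A_{1,v}$.
\end{itemize}

Through reduction at $\bar v$, the endomorphism $e$ acts on the prime-to-$p$ torsion of $A_1$. On the $\ell$-adic Tate module it commutes with $N$.

\hd{3.2. Lemma.} {\it Each field factor $R$ of the algebra $E[e]\subset\End(A_{1,v})\otimes\Q$ has a place $\p\mid p$ such that $0$ and $1$ are not both slopes of the $\p$-part of $A_{1,v}[p^\infty]$.}

\begin{proof}
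An $E$-embedding $R\to\Qb$ singles out an eigenspace of $e$ in $V_1\otimes_E\Qb_\ell$. Let $\Omega$ be the set of weights of $T$ on this eigenspace. Let $\nu$ be a $p$-adic valuation of $\Qb$ with $\nu(|k|)=1$, and let $\p$ be the place that it induces on $R$. The slopes of the $\p$-part are the numbers $\nu(\chi(\pi))$ with $\chi\in\Omega$.

All $\chi\in\Omega$ agree on $T_1$. The ideal $\n'$ acts on $V_1\otimes_E\Qb_\ell$ by a sum of non-trivial minuscule modules. Hence $\n'$ has a root $\alpha$ with $\langle\chi,\alpha^\vee\rangle=1$ for all $\chi\in\Omega$. Each $\chi-\alpha$ is then a weight as well.

The number $\alpha(\pi)$ is a unit outside $p$, all its complex absolute values are $1$, and it is not a root of unity. So we can choose $\nu$ with $\nu(\alpha(\pi))\ne0$. The set of slopes and its translate by $-\nu(\alpha(\pi))$ both lie in $[0,1]$. The lemma follows.
\end{proof}

Let $q$ be a large prime and $\q\mid q$ a prime of $E$ of degree one. The reduction of $H$ acts on $A_1[\q]\cong\F_q^m$. Let $H(\F_q)^+$ be the subgroup of $H(\F_q)$ generated by the elements of order $q$. It is quasi-simple, and it is the image of the $\F_q$-points of the simply connected cover.

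\hd{3.3. Lemma.} {\it The orbits of $e$ in $\End(A_1[\q])$ under conjugation satisfy
$$|\Gal(K)\cdot e|\le \frac Cq\,|H(\F_q)^+\cdot e| .$$}

\begin{proof}
Work over $E_\q=\Q_q$. Let $\g'\subset\m$ be the projection of $\Lie G_q$, and $e'\in\g'$ that of $e$.

We claim that $e'\neq0$ and $\g'\ne\m$. Let $U$ be a simple $M$-submodule of $V_1\otimes_E\Qb$. It is cut out by endomorphisms, so the eigenvalues of $\pi$ and of $e$ on $U$ are the same at $q$ and at $\ell$. At $\ell$, the element $e$ is not scalar on $U$, because $T_1$ contains the coroots of $\n'$. So $e'\ne0$. The rank of $\g'$ is the rank of the group generated by the ratios of the eigenvalues of $\pi$ on $U$. At $\ell$ this is less than the rank of $\m$, by Lemma 1.1.7 and our assumption. So $\g'\neq\m$.

Since $e'$ is semisimple, the subalgebra generated by $[\m,e']$ is a non-zero ideal, and so it is $\m$. Hence $[\g',e']\ne[\m,e']$. Put $u=\dim[\m,e']$. The $G_q$-orbit of $e$ has dimension at most $u-1$. Its degree is bounded, because $\GL_m$ has only finitely many conjugacy classes of semisimple subgroups in characteristic zero. The special fibre of its closure over $\Z_q$ has at most $Cq^{u-1}$ rational points. This bounds the Galois orbit.

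The operator $\mathrm{ad}(e)$ is killed by a fixed separable polynomial. So for large $q$ it has rank $u$ on the reduction of $\m$. The stabilizer of $e$ in the reduction of $H$ is a linear section of dimension at most $\dim H-u$. It has at most $Cq^{\dim H-u}$ rational points, while $|H(\F_q)^+|\ge cq^{\dim H}$. So the second orbit has at least $cq^u$ elements.
\end{proof}

\hd{3.4. The Shimura variety.}
Let $\mathbf G\subset\mathrm{GSp}(V_1)$ be the $\Q$-group generated by $\Res_{E/\Q}H$ and the connected center of $M_{A_1}$. It contains $M_{A_1}$. With the Hodge structure $h$ of $A_1$ it forms a Shimura datum of Hodge type.

Choose $n_0\ge3$ prime to $p\ell$. We take it so large that, on any abelian variety with a polarization of the same degree as that of $A_1$, two endomorphisms that have the Rosati norm of $e$ and agree on the $n_0$-torsion are equal. Let $\mathbf U\subset\mathbf G(\mathbb A_f)$ be the group of elements that preserve $L_1\otimes\widehat\Z$ and are trivial modulo $n_0$. Let $S$ be the connected component of the Shimura variety of level $\mathbf U$ that contains $[h,1]$. Then
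$$S(\C)=\Lambda\backslash X^+,$$
where $X^+$ is a hermitian symmetric domain and $\Lambda\subset H(E)$ is a neat arithmetic group. We assume that $S$, the point $[h,1]$, and the universal abelian scheme with its $\cO_E$-action are defined over $K$, and that the fibre at $[h,1]$ is $A_1$.

Let $\cO_v$ be the local ring of $v$. Let $\cS$ be the normalization in $S$ of the Siegel moduli scheme of level $n_0$ over $\cO_v$. The universal abelian scheme $\cA$ and its $\cO_E$-action extend over $\cS$. Fix an immersion $\cA\subset\PP^r_{\cO_v}$ such that $\cO(1)$ is the product of a symmetric rigidified line bundle and the pull back of a line bundle $\cM$ on $\cS$. The zero section then gives an immersion of $S$. Degrees and logarithmic Weil heights refer to these immersions.

\hd{3.5. The Hecke orbit.}
For $g\in N$ put $y_g=[h,g]$. The fibre $A_g$ of $\cA$ at $y_g$ comes with an $\ell$-power quasi-isogeny to $A_1$, under which its $\ell$-adic lattice is $g(L_1\otimes\Z_\ell)$. We use it to identify the prime-to-$\ell$ torsion of $A_g$ with that of $A_1$. Two standard facts will be used.

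\medskip
(a) An element $\sigma\in\Gal(K)$ takes $y_g$, together with a prime-to-$\ell$ torsion point $P$, to $y_{\rho_\ell(\sigma)g\rho_\ell(\sigma)^{-1}}$ together with $\sigma P$.

(b) At every level, all the points $[h,g]$ with $g\in N$ lie on the connected component of $[h,1]$. This is strong approximation for the simply connected cover of $H$. In particular $y_g\in S(\Qb)$.

\medskip
Let $N_n$ be the set of $g\in N$ such that $\ell^ng$ maps $L_1\otimes\Z_\ell$ into itself. Put $\Sigma_n=\{y_g:g\in N_n\}$. This set is Galois-stable.

\hd{3.5.1. Lemma.} {\it For large $n$ we have $|\Sigma_n|\ge\exp(cn)$. Every torsion point in a fibre of $\cA$ over $\Sigma_n$ has height at most $Cn$.}

\begin{proof}
A root subgroup of $N$ already gives exponentially many lattices $g(L_1\otimes\Z_\ell)$ with $g\in N_n$. Suppose that $y_g=y_{g'}$. Then $g'\in\delta g\mathbf U$ for some $\delta\in\mathbf G(\Q)$ that fixes $h$. This $\delta$ is $E$-linear and commutes with $M_{A_1}$, so it is central in $\mathbf G$. Its image in $\mathbf G/\mathbf G^\der$ lies in a fixed arithmetic subgroup, and that subgroup is finite. So there are finitely many possibilities for $\delta$. This proves the first assertion.

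For $g\in N_n$, there is an isogeny from $A_g$ to $A_1$ of degree at most $\exp(Cn)$. So the Faltings height of $A_g$, and hence the height of $y_g$, is at most $Cn$ [Fa]. The second assertion follows from the Silverman--Tate comparison of naive and canonical heights [DGH, Thm.~A.1].
\end{proof}

Each $A_g$ has good reduction at $\bar v$, so $y_g$ has a reduction in $\cS_k$. Let $Z\subset\cS_k$ be the reduced closure of the set of these reductions, for all $g\in N$.

\hd{3.6. Proposition.} {\it The abelian scheme $\cA_Z$ has an endomorphism that induces $e$ on the reduction of every $A_g$. The scheme $Z$ is projective over $k$.}

\begin{proof}
Since $e$ commutes with $g$, it preserves the lattice of $A_g$. So it is an endomorphism of the reduction of $A_g$. Its Rosati norm and its matrix on the $n_0$-torsion do not depend on $g$. The scheme of endomorphisms of $\cA_k$ with this norm and this matrix is finite and unramified over $\cS_k$. It is injective on geometric points, by the choice of $n_0$. So it is a closed subscheme, and it contains $Z$. This gives the endomorphism, which we still call $e$. By density, $E[e]$ acts on $\cA_Z$ up to isogeny.

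On a dense open subset $Z^\circ$ of $Z$, each $\p$-part of the $p$-divisible group has the same slopes as for $A_{1,v}$. Suppose that $Z$ is not proper. Since $Z$ is finite over the moduli scheme, $Z^\circ$ then has a point over a complete discretely valued field at which the abelian variety has semistable reduction with non-zero toric part. The algebra $E[e]$ acts on the rational cocharacter group of this torus. It also acts on the rational period lattice, which is an isomorphic module. Some field factor $R$ acts non-trivially. For \emph{every} place $\p\mid p$ of $R$, the $\p$-part then has a non-zero multiplicative subgroup and a non-zero \'etale quotient. This contradicts Lemma 3.2.
\end{proof}

\section{Two uniform estimates}

We need to control the monodromy of subvarieties of $S$, and the number of sections on thickenings of covers of $Z$.

Lift a finite set of generators of $\Lambda$ to the simply connected cover of $H$, over a finite extension $E'$ of $E$. Let $\cQ$ be the set of sufficiently large primes $q$ that split completely in $E'$. For each of them fix a prime $\q\mid q$ of $E$. The set $\cQ$ has positive density. For $q\in\cQ$, reduction modulo $\q$ maps $\Lambda$ into $H(\F_q)^+$.

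\hd{4.1. Proposition.} {\it There is a constant $c_1\geq1$ with the following property. Let $Y\subset S_{\Qb}$ be an irreducible closed subvariety of positive dimension that contains some $y_g$. Suppose that its degree is at most $\delta$, where $\delta\ge2$. Let $\Lambda_Y\subset\Lambda$ be the image of the fundamental group of the smooth locus of $Y(\C)$. Then one can remove at most $\delta^{c_1}$ primes from $\cQ$ so that, for any distinct remaining primes $q_1,\dots,q_s$, the group $\Lambda_Y$ maps onto $\prod_i H(\F_{q_i})^+$.}

\begin{proof}
\emph{Density.} The period map on $Y$ is not constant, so $\Lambda_Y$ is infinite. By [An, Thm.~1], the identity component of its $\Q$-Zariski closure is normal in the generic Mumford--Tate group of $Y$. That group contains the Mumford--Tate group of $y_g$, whose derived group maps onto $H$ over $E$. So the $E$-Zariski closure of $\Lambda_Y$ in $H$ is infinite and has normal identity component. Hence it is $H$. This is where we use that $M$ is the Mumford--Tate group, and not just some group that contains it.

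\emph{Generators.} Cover $S(\C)$ by finitely many contractible open semialgebraic sets. Over each, choose a section of $X^+\to S(\C)$. The transition elements form a finite subset of $\Lambda$.

The variety $Y$ is cut out by forms of degree at most $\delta$. A dense open part $Y^\circ$ of its smooth locus is defined by the non-vanishing of one Jacobian minor. By the Thom--Milnor bound, $Y^\circ(\C)$ meets our open sets in at most $\delta^C$ connected pieces in total. Take a spanning tree in the graph of overlaps of these pieces. We see that a conjugate of $\Lambda_Y$ is generated by words of length at most $\delta^C$ in the transition elements. These generators have matrix entries of size at most $\exp(\delta^{C})$ at every infinite place.

\emph{Reduction.} By Jordan's theorem there is an integer $J$, depending only on $m$, such that $J$-th powers commute in every subgroup of $\GL_m(\F_q)$ of order prime to $q$. Fix a non-zero polynomial function $\Phi$ on a power of $H$ such that $\Phi(x_1,x_2,\dots)\neq0$ implies two things: the $\Ad x_i$ span $\End(\Lie H)$, and $x_1^J$ does not commute with $x_2^J$. We may take the product of a determinant and an entry of $x_1^Jx_2^J-x_2^Jx_1^J$.

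Consider the linear forms on polynomials of degree at most $\deg\Phi$ that are given by evaluation at words of length at most $t$ in our generators. Their span grows strictly with $t$ until it becomes stationary. So it is stationary after a bounded number of steps. Apply this to one variable at a time. By density, $\Phi$ is non-zero at some tuple of words of bounded length. Its value has bounded denominator and size at most $\exp(\delta^C)$. Remove the primes $q$ for which this value is not a $\q$-unit.

Let $q$ be a remaining prime and let $\bar\Lambda$ be the image of $\Lambda_Y$ modulo $\q$. Then $\bar\Lambda$ acts absolutely irreducibly on $\Lie H$, and it contains elements of order $q$. Let $H'$ be the algebraic group generated by the one-parameter groups $t\mapsto x^t$, for $x\in\bar\Lambda$ of order $q$. Since $q$ is large, $H'$ lies in the reduction of $H$. Its Lie algebra is non-zero and $\bar\Lambda$-stable, so $H'$ is the whole reduction. By Nori's theorem [Nor, Thm.~B], the elements of order $q$ in $\bar\Lambda$ and those in $H'(\F_q)$ generate the same group. So $\bar\Lambda=H(\F_q)^+$.

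For distinct large primes, these quasi-simple groups have non-isomorphic simple quotients. Goursat's lemma gives the assertion about products.
\end{proof}

Let $I$ be the ideal of $Z$ in $\cS$. Let $\widetilde\cS\to\cS$ be finite \'etale, and let $\widetilde Z$ be a union of connected components of the preimage of $Z$. For $t\ge1$, let $\widetilde Z_t$ be the part supported on $\widetilde Z$ of the subscheme defined by $I^t$.

\hd{4.2. Lemma.} {\it There are a constant $C$ and an integer $c_2$ with the following property. Suppose that $\widetilde Z\to Z$ has degree at most $\Delta'$ everywhere. Let $\cN$ be a line bundle on $\widetilde\cS$ that equals the pull back of $\cM^{a}$ up to torsion, where $a\geq0$. Then
$$\mathrm{length}\ H^0(\widetilde Z_t,\cN)\le C\,\Delta'\,(a+t)^{c_2}.$$}

\begin{proof}
Let $P=\mathrm{Proj}\big((\bigoplus_jI^j/I^{j+1})[z]\big)$ be the projective completion of the normal cone. It is projective over $k$ by Proposition 3.6. Put $\widetilde P=P\times_Z\widetilde Z$. Filter by powers of $I$. Since $z$ is not a zero divisor, the length in question is at most $h^0(\widetilde P,\cN')$, where $\cN'=\cN\otimes\cO_P(t-1)$. Fix a very ample bundle $\cH$ on $P$. Then $\cH^b\otimes\cN'^{-1}$ is nef on $\widetilde P$ for some integer $0\le b\le C(a+t)$.

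Over $\bar k$, the sheaf $\cO_P$ has a fixed finite filtration by twists of structure sheaves of integral subschemes. So it suffices to prove the following claim. If $P'\subset P_{\bar k}$ is reduced of pure dimension $d$, and $\cH^b\otimes\cN'^{-1}$ is nef on its preimage $\widetilde P'$, then
$$h^0(\widetilde P',\cN')\le\Delta'\,\deg(P')\,(b+1)^d.$$
This is clear for $d=0$. For $d>0$, take $b+1$ general hyperplane sections of $P'$. On an irreducible component of $\widetilde P'$ of degree $\delta$, a non-zero section of $\cN'$ has a zero divisor of degree at most $b\delta$. So it cannot vanish over all $b+1$ hyperplane sections. The claim follows by induction on $d$.
\end{proof}

\section{The auxiliary polynomial and the proof of Theorem 1.3.4}

\hd{5.1. Proposition.} {\it For each integer $\kappa\ge1$ there is an integer $\kappa'$ such that the following holds for all large $n$. Let $Y\subset S_{\Qb}$ be an irreducible closed subvariety of positive dimension and of degree at most $n^\kappa$. Then $Y\cap\Sigma_n$ lies in a proper closed subset of $Y$ of degree at most $n^{\kappa'}$.}

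\begin{proof}
We may assume that there is a point $y_0\in Y\cap\Sigma_n$. Put
$$s=(m^2+2)c_2+1,\qquad X=\lceil n^{c_1\kappa+1}\rceil,\qquad D=(2X)^{m^2},\qquad t=X^{m^2+2}.$$

\emph{Part I. The cover.} For large $n$, Proposition 4.1 gives primes $q_1,\dots,q_s\in\cQ\cap[X,2X]$ such that $\Lambda_Y$, and hence $\Lambda$, maps onto $\Pi=\prod_iH(\F_{q_i})^+$. Choose a basis of each $A_1[\q_i]$. Together these bases form a point $P\in A_1^{ms}$. Let $\Theta$ be the image of $\Gal(K)$ in $\prod_i\GL(A_1[\q_i])$. It normalizes $\Pi$.

For $g\in N$ and $\sigma\in\Gal(K)$, let $Q(g,\sigma)$ be the point of $A_g^{ms}$ given by $\sigma P$. Consider the fibre product of the $\cA[q_i]^m$ over $\cS$, which is finite \'etale over $\cS$. Let $\widetilde\cS$ be its connected component through $Q(1,1)$. It lies in $(\PP^r)^{ms}$.

By 3.5 (b), for fixed $\sigma$ all the points $Q(g,\sigma)$ lie on one geometric component $\widetilde S^\sigma$ of the generic fibre of $\widetilde\cS$. The fibre of $\widetilde\cS$ over each $y_g$ is $\Pi\Theta\cdot P$. So $\widetilde\cS\to\cS$ has degree $\Delta=|\Pi\Theta|\le D^s$.

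\emph{Part II. The orbit meets few sheets.} Let $\widetilde Z$ be the union of the connected components of $\widetilde\cS\times_\cS Z$ that contain the reduction of some $Q(g,\sigma)$. The condition that $e$ acts on the universal tuple of torsion points by a given matrix is open and closed. So everywhere on $\widetilde Z$, the matrix of $e$ is one of its matrices in the bases $\sigma P$.

Each connected component of $Z$ contains the reduction of some $y_g$. Count the points of $\widetilde Z$ above such a reduction, and use Lemma 3.3. The degree of $\widetilde Z\to Z$ is everywhere at most
$$\Delta'=\Delta\,\frac{|\Theta\cdot e|}{|\Pi\Theta\cdot e|}\ \le\ \Delta\,\frac{|\Theta\cdot e|}{|\Pi\cdot e|}\ \le\ \Delta\,(C/X)^s .$$

\emph{Part III. The polynomial.} On the fibre of $\widetilde\cS$ over $y_0$, each of the $s$ blocks of $m$ coordinates takes at most $D$ values. Products of linear forms therefore show that forms of multidegree $(D,\dots,D)$ induce all functions on this fibre. Choose $\Delta$ monomials of this multidegree that are linearly independent on it.

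These monomials are sections of $\cN=\cO(D,\dots,D)$. A symmetric rigidified line bundle is torsion on torsion points. So on $\widetilde\cS$ the bundle $\cN$ is the pull back of $\cM^{msD}$ up to torsion. By Lemma 4.2 and the choice of $s$,
$$\mathrm{length}\ H^0(\widetilde Z_t,\cN)\le C\Delta X^{-s}t^{c_2}=C\Delta/X .$$
For large $n$ this group has fewer than $2^\Delta$ elements. So two different subsums of our monomials agree on $\widetilde Z_t$. Let $\Psi$ be their difference. It has at most $\Delta$ terms, with coefficients $\pm1$. It vanishes on $\widetilde Z_t$, and it is not identically zero on the fibre over $y_0$.

\emph{Part IV. The product formula.} Let $Q=Q(g,\sigma)$ with $g\in N_n$. By 3.5 (a), every conjugate of $Q$ over $K$ has the same form, and its field of definition is unramified at $v$. So each conjugate reduces into $\widetilde Z$ at $\bar v$, and $I$ pulls back into the ideal generated by a uniformizer of $v$. It follows that, in primitive coordinates, $\Psi(Q)$ is divisible by the $t$-th power of that uniformizer at \emph{every} place above $v$.

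If $\Psi(Q)\ne0$, the product formula and Lemma 3.5.1 give
$$t\,\frac{\log|k|}{[K:\Q]}\le\log\Delta+CDn\le CX^{m^2+1}.$$
This is false for large $n$. Hence $\Psi(Q(g,\sigma))=0$ for all $g\in N_n$ and all $\sigma$.

\emph{Part V. Descent to $Y$.} Choose $\sigma$ such that $\Psi$ is non-zero at a point of $\widetilde S^\sigma$ over $y_0$. The groups $\Lambda_Y$ and $\Lambda$ have the same image $\Pi$, so $\widetilde Y=\widetilde S^\sigma\times_SY$ is irreducible. The zero set of $\Psi$ on $\widetilde Y$ therefore projects to a proper closed subset $Y'$ of $Y$. By Part IV, $Y'$ contains $Y\cap\Sigma_n$.

It remains to bound the degree of $Y'$. Multiplication by $q$ on $\cA$ is obtained by $O(\log q)$ additions. B\'ezout's inequality, applied in affine charts to the graphs of these additions, shows that $\cA[q]$ has degree at most $q^C$. Now $\widetilde Y$ is an irreducible component of the fibre product of $Y$ and $ms$ such schemes, and $\Psi$ has total degree $msD$. Another application of B\'ezout's inequality bounds $\deg Y'$ by a fixed power of $X$.
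\end{proof}

\hd{5.2. Proof of Theorem 1.3.4.}
Take $n$ large and start with $Y=S$. Apply Proposition 5.1, and pass to an irreducible component of the resulting subset that contains as many points of $\Sigma_n$ as possible. Repeat. At each step the dimension drops, the degree stays bounded by a fixed power of $n$, and the number of points is divided by at most a fixed power of $n$. After at most $\dim S$ steps we reach a single point. So $|\Sigma_n|\le n^C$. This contradicts Lemma 3.5.1. \qed

\section{The proof of the Main Theorem}

An element that commutes with the endomorphisms of $A\times A'$ preserves $V_{A,\C}$. So the Main Theorem for $A\times A'$, with a product polarization, implies it for $A$. By Lemma 2.4 we may assume that $A$ is saturated for $\iota_1$ and $\iota_2$.

All groups in this section are complex. Write $\rho_i=\rho_{\iota_i}$ and $G_i=G_{\iota_i}$. Let $Z_0$ be the common connected center of $G_1$, $G_2$ and $M_\C$. Let $\Gamma$ be the common component group, a finite quotient of $\Gal(K)$.

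\hd{6.1. The group $F$.}
Choose a module in each class of $\cW$. For $W\in\cW$, let $W^*$ be the chosen module in the dual class. There is a $\dd$-invariant perfect pairing $W\times W^*\to\C$, unique up to a scalar. Let $F\subset\prod_{W\in\cW}\GL(W)$ be the subgroup that preserves these pairings. It has one general linear factor for each pair $W\neq W^*$, and one symplectic or full orthogonal factor for each $W=W^*$.

Each $\dd$-isotypic component of $V_\C$ is a tensor product of members of $\cW$ with a multiplicity space. So $F$ acts on $V_\C$. The action is faithful by 2.3 (a). It preserves $\psi$ and commutes with $\End_\dd(V_\C)$, hence with $Z_0$ and with the endomorphisms of $A$. The group $F$ contains $M^\der_\C$. It is normalized by every element of $\GL(V_\C)$ that normalizes $\dd$. Since $F$ acts trivially on $V^0$, condition 2.3 (b) gives
\begin{equation}
F\cap G_i=G_i^\der .
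\end{equation}
Theorem 1.1.2 and Proposition 2.6 give two properties.

\medskip
(i) For all $\sigma$ we have $\rho_1(\sigma)FZ_0=\rho_2(\sigma)FZ_0$.

(ii) If $\sigma$ is a Frobenius element at a good place prime to $\ell_1\ell_2$, then $\rho_1(\sigma)$ and $\rho_2(\sigma)$ are conjugate under $FZ_0$.

\medskip
We will conjugate $\rho_2$ several times by elements of $F$. This preserves (1), (i) and (ii). By Chebotarev's theorem, the images of the Frobenius elements in (ii) are Zariski dense in each coset $\rho_i(\sigma)G_i$.

\hd{6.2. Step 1: the identity components.}
{\it After conjugating $\rho_2$ by an element of $F$, we have $G_1=G_2$.}

\medskip
Apply Theorem 1.1.4 and Proposition 2.6 over the field cut out by $\Gamma$. After a conjugation in $M_\C^\der$, the groups $G_1$ and $G_2$ have a common maximal torus. So their derived Lie algebras have a common Cartan subalgebra $\mathfrak t$.

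Let $W\in\cW$. By Theorem 1.3.4, exactly one simple ideal of $\Lie G_i$ acts non-trivially on $W$. Let $R_i\subset\mathfrak t^*$ be its root system. We claim that $R_1=R_2$.

Both systems span the same real space as the weights $\chi$ of $W$. The tensor $\sum\chi\otimes\chi$ gives this space a Euclidean structure that is invariant under both Weyl groups. Differences of weights lie in the root lattice, and every root is such a difference. The shortest non-zero vectors of a root lattice are the short roots; in the simply laced case we call all roots short. So $R_1$ and $R_2$ have the same short roots, namely the shortest non-zero differences of weights.

Recall that the $R_i$ are classical and that $W$ is minuscule. If the system of short roots is reducible, both $R_i$ are of type $B_n$, and the long roots are the sums of two orthogonal short roots. If it is irreducible, then each $R_i$ either equals it or is of type $C_n$. In the second case the long roots are twice the weights of $W$. So $R_1\neq R_2$ could only happen with $W$ symplectic for one group and orthogonal for the other. But then $W=W^*$ by Lemma 2.5, and both forms are multiples of the $\dd$-invariant form. This proves the claim.

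Hence there is an isomorphism $\Lie G_1^\der\to\Lie G_2^\der$ that is the identity on $\mathfrak t$. It preserves the character of each $W$. Choose intertwining operators $f_W\in\GL(W)$, and scale them so that they preserve the pairings. They form an element of $F$ that conjugates $G_1^\der$ to $G_2^\der$ and centralizes $Z_0$. This completes Step 1.

\medskip
Write $G=G_1=G_2$. For a simple ideal $\g$ of $\Lie G$, let $G_\g$ be the corresponding subgroup, and let $\cW_\g$ be the set of $W\in\cW$ on which $\g$ acts non-trivially. By Theorem 1.3.4, the sets $\cW_\g$ partition $\cW$. So we have direct products
$$F=\prod_\g F_\g,\qquad G^\der=\prod_\g G_\g,\qquad G_\g\subset F_\g .$$
By Lemma 2.5, the members of $\cW_\g$ are pairwise non-isomorphic minuscule $\g$-modules. By (i), $\rho_1$ and $\rho_2$ induce the same permutation action of $\Gamma$ on $\cW$, and so on the ideals $\g$. Let $\Gamma_\g$ be the stabilizer of $\g$.

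We will use Shapiro's lemma in the following form. Let $\Gamma$ act on an abelian group $\prod_\g B_\g$ compatibly with its action on the indices. Then a cocycle $b$ is a coboundary if, for every $\g$, its component $b_\g$ is a coboundary on $\Gamma_\g$.

\hd{6.3. Step 2: the outer actions.}
{\it After conjugating $\rho_2$ by an element of $F$ that normalizes $G$, the homomorphisms $o_1,o_2:\Gamma\to\Out(\Lie G^\der)$ defined by $\rho_1,\rho_2$ are equal.}

\medskip
Let $O_\g\subset\Out(\g)$ be the group of diagram automorphisms that fix every member of $\cW_\g$. It is the image of the normalizer of $G_\g$ in $F_\g$, and it has order at most $2$. By (i),
$$b(\sigma)=o_2(\sigma)o_1(\sigma)^{-1}$$
is a cocycle with values in $\prod_\g O_\g$. It suffices to show that $b_\g(\sigma)=1$ for $\sigma\in\Gamma_\g$.

We may assume $O_\g\ne1$. Then every diagram automorphism that preserves the set $\cW_\g$ lies in $O_\g$. This needs checking only in type $D_4$, where $\cW_\g$ has a single element. So we must show that $\rho_1(\sigma)$ acts on $\g$ by an inner automorphism if and only if $\rho_2(\sigma)$ does.

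Consider the characteristic polynomials of the elements of $\rho_i(\sigma)G$ acting on $\Lie F_\g$. By Schur's lemma, this action is determined by the action on $\g$. If the coset acts by inner automorphisms, the closure of the set of these polynomials has dimension equal to the rank of $\g$. If it acts through a diagram automorphism $\theta\ne1$, the dimension is at most the rank of $\g^\theta$, which is smaller. By (ii), the closure is the same for $i=1,2$. This completes Step 2.

\hd{6.4. Step 3: the central cocycle.}
Let $C_\g$ be the center of $F_\g$. By Schur's lemma it is the centralizer of $G_\g$ in $F_\g$. Put $\bar C_\g=C_\g/Z(G_\g)$, where $Z(G_\g)$ is the center of $G_\g$.

By Step 2, the element $\rho_2(\sigma)\rho_1(\sigma)^{-1}$ of $FZ_0$ acts on $G$ by an inner automorphism. In view of (1), there is a unique $a(\sigma)\in\prod_\g\bar C_\g$ with
$$\rho_2(\sigma)G=a(\sigma)\rho_1(\sigma)G .$$
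The map $a$ is a cocycle on $\Gamma$. If it is a coboundary, a last conjugation by an element of $\prod_\g C_\g$ proves the Main Theorem. So it remains to show that $a_\g$ is a coboundary on $\Gamma_\g$.

\hd{6.4.1. Lemma.} {\it If $\sigma\in\Gamma_\g$ has trivial image in $\Out(\g)$, then $\sigma$ acts trivially on $\bar C_\g$ and $a_\g(\sigma)=1$.}

\begin{proof}
Choose $x\in\rho_1(\sigma)G$ that centralizes $G_\g$. The members of $\cW_\g$ are pairwise non-isomorphic $\g$-modules, so $x$ fixes each of them. By Schur's lemma, $x$ centralizes $F_\g$. This gives the first assertion.

By (1) we have $F\cap Z_0\subset\prod Z(G_\g)$. So the map
$$\varphi:xFZ_0\to F_\g/Z(G_\g),\qquad \varphi(xfz)=f_\g\quad(f\in F,\ z\in Z_0),$$
is well defined. Since $x$ centralizes $F_\g$ and normalizes both $Z_0$ and the product of the other factors of $F$, the map $\varphi$ takes $FZ_0$-conjugate elements to $F_\g$-conjugate elements. Let $\tilde a\in C_\g$ lift $a_\g(\sigma)$. The images of $\rho_1(\sigma)G$ and $\rho_2(\sigma)G$ under $\varphi$ are $G_\g/Z(G_\g)$ and $\tilde aG_\g/Z(G_\g)$.

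By (ii), a Zariski dense set of elements of $G_\g$ are $F_\g$-conjugate to elements of $\tilde aG_\g$. Let $T_\g$ be a maximal torus of $G_\g$. The characteristic polynomials of $\tilde aG_\g$ on $\bigoplus_{W\in\cW_\g}W$ form a closed set, namely the image of $\tilde aT_\g$ under a finite map. This set therefore contains the characteristic polynomial of the identity. So $\tilde aT_\g$ contains the identity, and $\tilde a\in Z(G_\g)$.
\end{proof}

\hd{6.4.2. Lemma.} {\it Either $\bar C_\g$ is trivial, or it is a torus and $\Out(\g)$ has order $2$. In the second case, each $\sigma\in\Gamma_\g$ with non-trivial image in $\Out(\g)$ acts on $\bar C_\g$ by inversion.}

\begin{proof}
The group $C_\g$ has a factor $\C^\times$ for each pair $W\ne W^*$ in $\cW_\g$, and a factor $\{\pm1\}$ for each $W=W^*$. We claim that $Z(G_\g)$ maps onto the product of the factors $\{\pm1\}$.

Distinct minuscule modules have distinct non-trivial central characters. So the claim holds if there are at most two such factors. There can be three only in type $D_n$ with $n$ even, and only if $\cW_\g$ contains the standard module and both half-spin modules. By Theorem 1.1.6 and 2.3 (a), some non-zero coweight of $\g$ has at most two weights on each member of $\cW_\g$. The standard module forces it to be proportional to $(\pm1,\dots,\pm1)$. It then has $n/2+1\ge3$ weights on one of the half-spin modules. So this case does not occur, and the claim follows.

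Thus $\bar C_\g$ is a quotient of the product of the factors $\C^\times$. If there is such a factor, then $W$ and $W^*$ are non-isomorphic $\g$-modules. So $\g$ is of type $A_n$ with $n\ge2$, or of type $D_n$ with $n$ odd. In these types $\Out(\g)$ has order $2$, and its generator exchanges each $W$ with $W^*$. It therefore inverts each factor $\C^\times$.
\end{proof}

By Lemma 6.4.1, the cocycle $a_\g$ on $\Gamma_\g$ is inflated from the image of $\Gamma_\g$ in $\Out(\g)$. By Lemma 6.4.2, the first cohomology of that image with coefficients in $\bar C_\g$ is either zero or $\bar C_\g/\bar C_\g^{\,2}$. The latter vanishes too, because a torus is divisible. So $a_\g$ is a coboundary. This proves the Main Theorem. \qed

\hd{6.5. Proofs of 1.3.2 and 1.3.3.}
The element $f$ conjugates the two groups $\cG_\iota\cap\Sp(V_\C,\psi)$. The maximal compact subgroups of such a group are all conjugate. This gives Corollary 1.3.2.

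The cohomology groups in Corollary 1.3.3 are algebraic representations of $\mathrm{GSp}(V,\psi)$. A Galois group and its Zariski closure have the same invariant subspaces, which gives (a). The Tate classes are the $G_\iota$-invariants, and $f$ identifies them $\Gamma$-equivariantly for $\iota_1$ and $\iota_2$. Taking $\iota_2=\tau\iota_1$ with $\tau\in\mathrm{Aut}(\C)$ shows that the character is rational, hence integer-valued. This gives (b). \qed

\hd{6.6. Concluding remarks.}
(a) The Main Theorem matches the groups coset by coset. It does not assert that $f$ matches the individual Frobenius conjugacy classes inside these groups.

(b) Theorem 1.3.4 also restricts the ways in which Conjecture 1.1.1 could fail. Suppose that $\End(A_{\Qb})=\Z$. Then $V_\C$ is a tensor product of self-dual modules $W$, one for each simple factor of $M_\C$. By Theorem 1.3.4 and irreducibility, these modules correspond bijectively to the simple ideals $\g$ of $\Lie G_\iota$. If each $\g$ is all of $\mathfrak{sp}(W)$ or $\mathfrak{so}(W)$, the conjecture holds. This is always so when $\dim A=4$. The only other possibilities are middle exterior powers, spin modules and half-spin modules.

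(c) Our method does not reach these remaining cases. It needs a normal subgroup of $G_\ell$ that commutes with a non-central element of a Frobenius torus, and a simple group has none.

\begin{thebibliography}{FKRS}

\bibitem[An]{An} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem[BK]{BK} G. Banaszak and K. Kedlaya, \emph{An algebraic Sato--Tate group and Sato--Tate conjecture}, Indiana Univ. Math. J. 64 (2015).

\bibitem[Bl]{Bl} D. Blasius, \emph{A $p$-adic property of Hodge classes on abelian varieties}, in Motives, Proc. Sympos. Pure Math. 55, Part 2 (1994).

\bibitem[BP]{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem[CC]{CC} V. Cantoral-Farf\'an and J. Commelin, \emph{The Mumford--Tate conjecture implies the algebraic Sato--Tate conjecture of Banaszak and Kedlaya}, Indiana Univ. Math. J. 71 (2022).

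\bibitem[Ch]{Ch} W. C. Chi, \emph{$\ell$-adic and $\lambda$-adic representations associated to abelian varieties defined over number fields}, Amer. J. Math. 114 (1992).

\bibitem[Chn]{Chn} C. Chin, \emph{Independence of $\ell$ of monodromy groups}, J. Amer. Math. Soc. 17 (2004).

\bibitem[Co]{Co} J. Commelin, \emph{The Mumford--Tate conjecture for products of abelian varieties}, Algebr. Geom. 6 (2019).

\bibitem[De1]{De1} P. Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, Part 2 (1979).

\bibitem[De2]{De2} P. Deligne, \emph{Hodge cycles on abelian varieties}, Lecture Notes in Math. 900 (1982).

\bibitem[DGH]{DGH} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021).

\bibitem[Dr]{Dr} V. Drinfeld, \emph{On the pro-semisimple completion of the fundamental group of a smooth variety over a finite field}, Adv. Math. 327 (2018).

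\bibitem[ELV]{ELV} J. Ellenberg, B. Lawrence and A. Venkatesh, \emph{Sparsity of integral points on moduli spaces of varieties}, Int. Math. Res. Not. (2023).

\bibitem[EY]{EY} B. Edixhoven and A. Yafaev, \emph{Subvarieties of Shimura varieties}, Ann. of Math. 157 (2003).

\bibitem[Fa]{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem[FKRS]{FKRS} F. Fit\'e, K. Kedlaya, V. Rotger and A. Sutherland, \emph{Sato--Tate distributions and Galois endomorphism modules in genus 2}, Compositio Math. 148 (2012).

\bibitem[Hu]{Hu} C. Y. Hui, \emph{Monodromy of Galois representations and equal-rank subalgebra equivalence}, Math. Res. Lett. 20 (2013).

\bibitem[Is]{Is} \emph{Odd Ising periods and their algebraic relations}, preprint, arXiv:2612.33855.

\bibitem[KZ]{KZ} M. Kisin and R. Zhou, \emph{Independence of $\ell$ for Frobenius conjugacy classes attached to abelian varieties}, arXiv:2103.09945.

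\bibitem[LP]{LP} M. Larsen and R. Pink, \emph{On $\ell$-independence of algebraic monodromy groups in compatible systems of representations}, Invent. Math. 107 (1992).

\bibitem[No]{No} R. Noot, \emph{Lifting systems of Galois representations associated to abelian varieties}, J. Ramanujan Math. Soc. 21 (2006).

\bibitem[Nor]{Nor} M. Nori, \emph{On subgroups of $\GL_n(\F_p)$}, Invent. Math. 88 (1987).

\bibitem[OA]{OA} OpenAI, \emph{Milne's rationality conjecture for abelian varieties}, preprint, September 2026, github.com/openai/math.

\bibitem[Pi]{Pi} R. Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. reine angew. Math. 495 (1998).

\bibitem[Sen]{Sen} S. Sen, \emph{Lie algebras of Galois groups arising from Hodge--Tate modules}, Ann. of Math. 97 (1973).

\bibitem[Se1]{Se1} J.-P. Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

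\bibitem[Se2]{Se2} J.-P. Serre, \emph{Propri\'et\'es conjecturales des groupes de Galois motiviques et des repr\'esentations $\ell$-adiques}, in Motives, Proc. Sympos. Pure Math. 55, Part 1 (1994).

\bibitem[Se3]{Se3} J.-P. Serre, \emph{Collected papers}, Vol. IV, Springer, 2000.

\bibitem[Va]{Va} A. Vasiu, \emph{Some cases of the Mumford--Tate conjecture and Shimura varieties}, Indiana Univ. Math. J. 57 (2008).

\bibitem[Za]{Za} Yu. G. Zarhin, \emph{Abelian varieties having a reduction of K3 type}, Duke Math. J. 65 (1992).

\end{thebibliography}

\end{document}
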